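\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Wb}{\overline{\mathcal{W}}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Perf}{\mathrm{Perf}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title[Exact Lagrangian submanifolds in plumbings]{Exact Lagrangian submanifolds \\ in plumbings of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A closed exact Lagrangian submanifold of a cotangent bundle has the homotopy type of the zero-section. As soon as several cotangent bundles are plumbed together, other topological types appear, because one can perform surgery at the plumbing points and apply Dehn twists. The natural problem is to decide whether anything essentially different can occur. We will solve this problem, at the level of diffeomorphism types of graded Lagrangian submanifolds, for plumbings of oriented three-manifolds with torsion-free fundamental groups. If torsion is allowed, the answer is complete for the aspherical prime summands and partial for the spherical ones.

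Fix a finite connected graph, with multiple edges allowed but no loops, and a closed connected oriented three-manifold $Q_v$ for each vertex $v$. Let $M$ be the Weinstein six-manifold obtained by plumbing the $T^*Q_v$ according to the edges, with any signs. We call the $Q_v \subset M$ the cores. Choose any grading of $M$ for which the cores have zero Maslov class; for a tree there is exactly one. Throughout, $L \subset M$ is a closed connected oriented exact Lagrangian submanifold with zero Maslov class.

\begin{theorem} \label{th:main}
For such $L$, the following holds.
\begin{enumerate}
\item \label{item:sum} If all $\pi_1(Q_v)$ are torsion-free, there are a set $S$ of vertices, signs, and an integer $m \geq 0$ such that $L$ is diffeomorphic to
\[
 \mathop{\#}_{v \in S} (\pm Q_v) \;\#\; m(S^1 \times S^2).
\]
\item \label{item:kernel} For arbitrary cores, the kernel of $\pi_1(L) \rightarrow \pi_1(M)$ is a free group.
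\item \label{item:summands} For arbitrary cores, each aspherical prime summand of $L$ is diffeomorphic to a prime summand of a core. The fundamental group of each spherical prime summand of $L$ embeds into that of a core.
\end{enumerate}
\end{theorem}

The empty connected sum is $S^3$. Thus a plumbing of three-spheres, along whatever graph, contains no such $L$ other than $S^3$ and connected sums of copies of $S^1 \times S^2$. If one of the spheres is replaced by a hyperbolic manifold $Q$, then $Q$ can appear as a summand, but only once, and no other hyperbolic manifold or lens space can.

Several parts of this picture have been studied before. For a single vertex, there is the theorem of Abouzaid and Kragh \cite{ab-nearby,kragh}, which followed work of Fukaya--Seidel--Smith and Nadler \cite{fss,nadler}. It holds in all dimensions and needs no assumption on the Maslov class. Abouzaid--Smith \cite{as} began the study of exact Lagrangian submanifolds in plumbings. They proved a generation theorem for the Fukaya category, and obtained a classification for two spheres plumbed at one point. A second line of argument uses the dilations of Seidel--Solomon \cite{ss} and their generalizations. In this way Ganatra--Pomerleano \cite{gp} restricted the diffeomorphism types of exact Lagrangian submanifolds in three-dimensional conic bundles, and Li \cite{li} obtained obstructions from exact Calabi--Yau structures. The case of Theorem \ref{th:main} in which all cores are spheres is close to these results, and so is our treatment of it. However, a plumbing with an aspherical core has no dilation. What appears to be new is the classification for general cores, and in particular for plumbings in which spheres and cores with infinite fundamental group occur together.

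The two kinds of cores are handled differently. Over a core with infinite fundamental group, the Floer complex of $L$ with a cotangent fibre is concentrated in one degree. Over a sphere this fails, because of Dehn twists, but there is a weight grading instead. By comparing the two in Hochschild homology, we will see that the spheres contribute nothing to the fundamental class of $L$ in the homology of $\pi_1(L)$.

Some questions remain. One would expect \eqref{item:sum} to hold in the presence of torsion as well; we do not prove this, and telling lens spaces apart would presumably require Reidemeister torsion. The assumption on the Maslov class is used essentially in Lemma \ref{th:concentration}. Nothing is claimed about Lagrangian isotopy classes.

\section{The wrapped Fukaya category}

We first collect the results from Floer theory which will be used. Write $\pi = \pi_1(L)$, $G = \pi_1(M)$, $G_v = \pi_1(Q_v)$, and let $i: \pi \rightarrow G$ be induced by inclusion. After choosing a spanning tree, $G$ is the free product of the $G_v$ and of the free group on the remaining edges. Let $\rho_v: G \rightarrow G_v$ be the retraction which kills all other factors. Modules over $G_v$ are regarded as $G$-modules through $\rho_v$, and $G$-modules as $\pi$-modules through $i$. Algebras are defined over $\Z$ and graded homologically.

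Let $Q_v^\circ$ be the complement of an open ball in $Q_v$, and $A_v = C_*(\Omega Q_v^\circ)$ the algebra of chains on its based loop space. The boundary sphere gives a map from the free algebra $\Z[z] \simeq C_*(\Omega S^2)$, $|z| = 1$, to $A_v$; we call the image of the generator $z_v$. Orient the edges. Let $\F$ be the free category whose objects are the vertices, with a generator $x_e$ along each edge $e$ and a generator $y_e$ in the opposite direction. Their degrees depend on the grading of $M$, and satisfy $|x_e| + |y_e| = 1$. Let $\W_-$ be the free product of $\F$ and the $A_v$. Define $\W$ by adjoining to $\W_-$ free generators $t_v$ of degree $2$, one at each vertex, with
\[
 dt_v = z_v - \mu_v .
\]
Here $\mu_v$ is a signed sum of the words $x_ey_e$ and $y_ex_e$ based at $v$; the signs will play no role. Finally, put $A = C_*(\Omega L)$, so that $HH_*(A)$ is the homology of the free loop space of $L$.

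The facts we need are these. All our three-manifolds are spin, and the background class is zero.
\begin{itemize}
\item[(F1)] Take one cotangent fibre of each core. These fibres form a full subcategory of the wrapped Fukaya category of $M$ which is quasi-equivalent to $\W$.
\item[(F2)] There is a class $\sigma \in HH_3(\W)$ which the open-closed map takes to the unit of symplectic cohomology. Consequently, over any field, the fibres split-generate $L$ equipped with any local system of finite rank.
\item[(F3)] There is an $A_\infty$-functor $f: \W \rightarrow \Perf(A)$. The object $E_v = f(v)$ is a finite twisted complex, generated by the intersection points of $L$ with the fibre. For a local system $\xi$, the $\W$-module $E \otimes_A \xi$ is the Floer module of $(L,\xi)$. Moreover, $f_*\sigma$ is, up to sign, the class $[L]$ of constant loops. We orient $L$ so that the sign is positive.
\end{itemize}
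All these constructions count discs, so they respect homotopy classes of paths in $M$. Thus $\W$ is graded by $G$: on $A_v$ this is the grading by components of the loop space, $x_e$ and $y_e$ have the classes of $e$ and its inverse, and $t_v$ has trivial class. Likewise $E$ is a $G$-graded $(\W,A)$-bimodule, with $A$ graded through $i$. We call a Hochschild chain \emph{contractible} if its class in $G$ is trivial. The unit is carried by contractible loops, so we can and do take $\sigma$ to be contractible.

Let $k$ be a field. A \emph{finite module} over a group is a finite-dimensional $k$-linear representation which factors through a finite quotient, and similarly for bimodules. In group cohomology, a bimodule always carries the conjugation action. A finite $\pi$-bimodule $N$ determines a $\W$-bimodule
\[
 N_E(u,v) = \Hom_A(E_u, E_v \otimes_A N).
\]
For a finite $G$-module $V$, let $V \otimes N$ be the bimodule with diagonal left action and the given right action. The $G$-grading of $E$ yields a natural isomorphism
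\begin{equation} \label{eq:twist}
 (V \otimes N)_E \cong V \otimes N_E,
\end{equation}
obtained by letting a homogeneous element of $E$ act on $V$ through its class in $G$. On the right hand side, a homogeneous element of $\W$ acts from the left on $V$ in the same way.

\begin{lemma} \label{th:faithful}
For each finite bimodule $N$, pullback by $f$ is an isomorphism
$H^*(L;N) = HH^*(A,N) \rightarrow HH^*(\W,N_E)$.
\end{lemma}

\begin{proof}
After extending $k$ and using a composition series, we may assume that $N = \Hom(\xi,\xi')$. The target is then the space of morphisms between the two Floer modules. By (F2) it has the same dimension as $HF^*((L,\xi),(L,\xi')) \cong H^*(L;N)$. It remains to show injectivity. Given $a \neq 0$ in the source, Poincar\'e duality provides a class $b$ with $\int_L \mathrm{tr}(ba) \neq 0$. By (F3), this number is the pairing of $f^*b \cdot f^*a$ with $\sigma$. So $f^*a \neq 0$.
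\end{proof}

We will use two elementary consequences of the presentation of $\W$. First, $\W$ is a homotopy pushout of $\F$ and the $A_v$ over copies of $\Z[z]$. For a bimodule $C$, with $C_v = C(v,v)$, this gives an exact Mayer--Vietoris sequence
\begin{equation} \label{eq:mv}
 HH^j(\W,C) \longrightarrow HH^j(\F,C) \oplus \bigoplus_v H^j(Q_v^\circ;C_v) \longrightarrow \bigoplus_v H^j(S^2;C_v).
\end{equation}
Secondly, $\W$ is obtained from $\W_-$ by adding free generators. Hence there are exact sequences, compatible with the pairings between cohomology and homology,
\begin{equation} \label{eq:relative}
\begin{aligned}
 & \textstyle\bigoplus_v H^0(C_v) \longrightarrow HH^3(\W,C) \longrightarrow HH^3(\W_-,C), \\
 & HH_3(\W_-,\W) \longrightarrow HH_3(\W) \longrightarrow \textstyle\bigoplus_v H_0(\W(v,v))\, \delta t_v.
\end{aligned}
\end{equation}
The symbol $\delta t_v$ stands for the one-form associated to $t_v$, placed in degree $3$.

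{\em References.} (F1) is the computation of Karabas--Lee \cite{kl}, based on the descent theorem of \cite{gps2}. For the existence of $\sigma$ see \cite{cdgg,gps1,gps2}; the generation criterion is from \cite{ab-criterion}, and local systems are added in \cite{ab-nearby}. The functor in (F3) is constructed in \cite{ab-loops}, and its compatibility with the open-closed map is proved in \cite{ab-fibre}.

\section{Three-manifold groups}

The group $\pi$ is the free product of a free group and of the groups $\pi_P = \pi_1(P)$, where $P$ runs over the irreducible prime summands of $L$ other than $S^3$. Each $P$ is spherical or aspherical. For $j \geq 2$,
\begin{equation} \label{eq:summands}
 H^j(\pi;N) = \bigoplus_P H^j(\pi_P;N),
\end{equation}
and similarly in homology. The image of $[L]$ in $H_3(\pi;\Z)$ is the sum of the classes $[P]$. Each $[P]$ generates $H_3(\pi_P;\Z)$, which is $\Z/|\pi_P|$ or $\Z$. For aspherical $P$, the functor $H^3(\pi_P;-)$ is that of coinvariants, and the same is true of $H^3(L;-)$.

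Let $D$ be the fundamental group of a closed oriented three-manifold; this includes $\pi$, $G_v$ and $G$. Let $p$ be a prime and $k = \mathbb{F}_p$. We need the following known properties.
\begin{itemize}
\item[(T1)] $D$ is residually finite and good. Goodness means that $H^*(D;N)$, for finite $N$, is the direct limit of the groups $H^*(\Gamma;N)$ over the finite quotients $\Gamma$ through which the action factors.
\item[(T2)] Cyclic subgroups of $D$ are separable. In particular, if $h \in D$ has infinite order, there is a finite quotient in which its order is divisible by $p$: separate $h$ from $\langle h^p \rangle$.
\item[(T3)] In the profinite completion $\widehat{\pi}$, the closure of $\pi_P$ is $\widehat{\pi}_P$. An element outside $\widehat{\pi}_P$ commutes with no nontrivial element of $\widehat{\pi}_P$.
\item[(T4)] An injective homomorphism between the fundamental groups of closed aspherical three-manifolds has image of finite index. An isomorphism is induced by a diffeomorphism.
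\end{itemize}
For a finite group $\Gamma$, write $k^\Gamma$ for the space of functions on it. Here is the way in which (T2) will be applied.

\begin{lemma} \label{th:efface}
Suppose that $h \in \pi$ acts trivially on a finite bimodule $N$, and that its image under a homomorphism from $\pi$ to a finite group $\Gamma$ has order divisible by $p$. Then the inclusion $N \rightarrow k^\Gamma \otimes N$, given by the constant functions, becomes zero in the $h$-coinvariants of the target.
\end{lemma}

\begin{proof}
The constant function is a sum over $\langle h \rangle$-orbits in $\Gamma$. In the coinvariants, the terms belonging to one orbit are all equal, and their number is divisible by $p$.
\end{proof}

Recall also that $HH_*(\Z\Gamma)$ is the homology of the free loop space of $B\Gamma$, for any group $\Gamma$. It is the direct sum, over conjugacy classes, of the homology groups of the centralizers. Connes' operator $B$ preserves this decomposition. It vanishes on the summand $H_*(\Gamma)$ belonging to the identity, since that component retracts to the constant loops. For finite $\Gamma$, the dual of $HH_3(k\Gamma)$ is $H^3(\Gamma;k^\Gamma)$. If $a \in H^3(\Gamma;k)$ and $\phi$ is a class function, the product $a\phi \in H^3(\Gamma;k^\Gamma)$ acts on the summand belonging to $g$ as $\phi(g)\,a$.

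{\em References.} The book \cite{afw} contains (T1), (T2) and the rigidity statement in (T4), with attributions. These depend on geometrization and, for goodness, on the work of Agol and Wise. For (T2) see also \cite{hamilton}. Property (T3) holds in any free profinite product \cite[Theorem 9.1.12]{rz}, and the first half of (T4) is a case of \cite{strebel}. For Hochschild homology of group rings see \cite{loday}.

\section{Cores with infinite fundamental group}

From now until the last step of the proof, we assume that all $G_v$ are torsion-free. Then each core is either a sphere or has infinite fundamental group, and in the second case we call the vertex $v$ \emph{infinite}. In this section $k = \mathbb{F}_p$, for an arbitrary prime $p$.

\begin{lemma} \label{th:image}
Suppose that $v$ is infinite and $E_v \not\simeq 0$. Then, for each finite bimodule $N$, there is a finite quotient $G_0$ of $G_v$ such that $H^3(L;N) \rightarrow H^3(L;k^{G_0} \otimes N)$ is zero. Moreover, the restriction map
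\begin{equation} \label{eq:restrict}
 HH^3(\W,N_E) \longrightarrow HH^3(\F,N_E)
\end{equation}
vanishes.
\end{lemma}

\begin{proof}
The $G$-grading splits the $A$-module $E_v$ into summands indexed by $G/i(\pi)$, only finitely many of which are nonzero. The group $G_v$ acts on $H_*(E_v)$, permuting these summands by translation. So it has a finite orbit in $G/i(\pi)$, which means that a finite index subgroup of $G_v$ is conjugate into $i(\pi)$. Therefore $\rho_v i(\pi)$ contains an element of infinite order. Lift it to $\pi$, take a power $h$ which acts trivially on $N$, and apply (T2) and Lemma \ref{th:efface}. This proves the first claim.

The generators of $\F$ act trivially on $k^{G_0}$. By \eqref{eq:twist}, replacing $N$ by $k^{G_0} \otimes N$ just tensors the target of \eqref{eq:restrict} with $k^{G_0}$. So the inclusion of $N$ induces an injective map on the target and the zero map on the source, which implies the second claim.
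\end{proof}

\begin{lemma} \label{th:concentration}
Let $v$ be infinite, and $\Gamma$ a finite quotient of $\pi$. Then $E_v \otimes_A \Z\Gamma$ is quasi-isomorphic to a projective $\Z\Gamma$-module placed in a single degree.
\end{lemma}

\begin{proof}
It suffices to show that, for every $p$, the complex $X = E_v \otimes_A k\Gamma$ has cohomology in at most one degree. Indeed, $E_v \otimes_A \Z\Gamma$ is then quasi-isomorphic to a $\Z$-free module in one degree. That module has finite projective dimension, so it is projective \cite[Chapter VI.8]{brown}.

Suppose otherwise. Take $N = \Hom_k(k\Gamma,k\Gamma)$, so that $C = N_E(v,v) = \End_k(X)$. The highest nonzero cohomology group $T$ of $C$ lies in a degree $m \geq 1$. For a finite $G_v$-module $V$, Lemma \ref{th:faithful} and \eqref{eq:twist} give a natural restriction map
\[
 r_V: H^{m+2}(L;V \otimes N) \longrightarrow H^{m+2}(Q_v^\circ;V \otimes C) = H^2(Q_v^\circ;V \otimes T).
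\]
The kernel of further restriction to $H^{m+2}(S^2;V \otimes C) = V \otimes T$ is
\[
 H^2(Q_v;V \otimes T) \cong H_1(G_v;V \otimes T).
\]
By \eqref{eq:mv}, this kernel is contained in the image of $r_V$.

On the other hand, we claim that $r_V = 0$. For $m \geq 2$ this is clear, since $L$ is three-dimensional. Let $m = 1$. By Lemma \ref{th:image}, a suitable inclusion $V \rightarrow k^{G_0} \otimes V$ induces zero on the source of $r_V$, while it is injective on $V \otimes T$. Hence $r_V$ takes values in $H_1(G_v;V \otimes T)$. Now let $G' \subset G_v$ be a normal subgroup of finite index which acts trivially on $V \otimes T$, and let $G''$ be the kernel of $G' \rightarrow H_1(G';k)$. The surjection $k[G_v/G''] \otimes V \rightarrow V$ is onto on the source of $r_V$, because $H^3(L;-)$ is right exact. On $H_1$ it induces the map $H_1(G'';V \otimes T) \rightarrow H_1(G_v;V \otimes T)$, which factors through $H_1(G';V \otimes T)$ and is zero. This proves the claim.

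Thus $H_1(G_v;V \otimes T) = 0$ for all $V$. Taking $V$ to be a permutation module, one finds that $H_1(-;k)$ vanishes on all finite index subgroups of $G'$. But by (T2), $G'$ has a finite quotient containing a subgroup of order $p$, and the preimage of that subgroup gives a contradiction.
\end{proof}

It follows that for infinite $v$, the complex $N_v = N_E(v,v)$ is an ordinary finite $G_v$-bimodule, depending exactly on $N$. If $N$ factors through $\Gamma$, the action of $G_v$ on the projective module of Lemma \ref{th:concentration} induces a map $HH^*(\Z\Gamma,N) \rightarrow HH^*(\Z G_v,N_v)$. By goodness, these maps assemble to
\[
 \Theta_v: H^*(\pi;N) \longrightarrow H^*(G_v;N_v).
\]
They commute with connecting homomorphisms and Yoneda products. After pulling back to $L$ and $Q_v^\circ$, they become the restriction maps in \eqref{eq:mv}.

A useful special case is $N = V \otimes k$ for a finite $G$-module $V$, which we simply write as $V$. Then $N_v = V \otimes \End(U_v)$, where $U_v$ is the cohomology of $E_v \otimes_A k$. By Lemma \ref{th:concentration}, $\dim U_v$ is independent of $p$. For $\beta \in H^*(G;V)$ one has
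\begin{equation} \label{eq:projection}
 \Theta_v(i^*\beta) = (\beta|G_v) \otimes \mathrm{id}_{U_v}.
\end{equation}
Indeed, the two sides are morphisms of cohomological functors of $V$ which agree in degree zero, and the higher cohomology of $G$ is effaceable on finite modules by (T1).

\begin{lemma} \label{th:rank}
If $Q_v$ has an aspherical prime summand, then $\dim U_v \leq 1$.
\end{lemma}

\begin{proof}
Since $H^1(S^2;N_v) = 0$, it follows from \eqref{eq:mv} that $\Theta_v$ is onto in degree one. Let $G' \subset G_v$ be a finite index subgroup acting trivially on $U_v$. By assumption $H^3(G';k) \neq 0$, and a nonzero class is pulled back from a finite quotient $G_0$ of $G'$. Let $I \subset kG_0$ be the augmentation ideal, and $\beta \in H^1(G';I)$ the class of the augmentation sequence. Every class coming from $H^3(G_0;k)$ is the image of $\beta^3$ under a module map $I^{\otimes 3} \rightarrow k$. So $\beta^2 \neq 0$.

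Let $V$ be the $G_v$-module coinduced from $I$. By Shapiro's lemma, for any $\phi,\psi \in \End(U_v)$ there are $a,b \in H^1(\pi;V)$ whose images under $\Theta_v$, restriction to $G'$, and the evaluation $V \rightarrow I$, are $\beta \otimes \phi$ and $\beta \otimes \psi$. The cup products $ab$ and $-ba$ agree, after exchanging the two factors of $V \otimes V$. Hence $\beta^2 \otimes (\phi\psi - \psi\phi) = 0$, and $\End(U_v)$ is commutative.
\end{proof}

{\em References.} The principle of restricting an object of the Fukaya category by using the fact that its endomorphisms form the cohomology of a manifold appears in \cite{seidel,fss,nadler}. Its combination with covering spaces is taken from \cite{ab-nearby}.

\section{The weight grading}

Let $\Wb$ be the category obtained from $\W$ by replacing each $A_v$ with $H_0(A_v) = \Z G_v$, and define $\Wb_-$ in the same way. Nothing changes at a sphere, where $Q_v^\circ$ is a ball. Since $\W$ is a semi-free extension of the $A_v$, the category $\Wb$ is a homotopy pushout. Hence a functor defined on $\W$ factors through $\Wb$, uniquely up to homotopy, as soon as the endomorphism complexes of the images of the infinite vertices have cohomology only in degree zero.

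In $\Wb$ we have $dt_v = -\mu_v$. This makes it possible to introduce an additional grading, the \emph{weight}, which counts the letters $y_e$ and $t_v$. Write the image of $\sigma$ in $HH_3(\Wb)$ as a finite sum $\sum_w \sigma_w$ of classes of weight $w$. Each of them is contractible.

\begin{lemma} \label{th:weight}
\begin{enumerate}
\item \label{item:exact} $\sigma_1 = B\tau$ for some contractible class $\tau \in HH_2(\Wb)$.
\item \label{item:other} If a class in $HH^3(\Wb,\Hom(\Wb,k))$ restricts to zero on $\Wb_-$, then it pairs trivially with $\sigma_w$ for all $w \neq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A contractible closed word is null-homologous in the graph, so it contains $x_e$ and $y_e$ equally often. Its degree is therefore the number of letters $y$ plus twice the number of letters $t$. In particular, a contractible word of degree zero consists only of group elements, and has weight zero. It follows that in the analogue of \eqref{eq:relative} for $\Wb$, the image of a contractible class is an integer combination of the $\delta t_v$. These have weight one, which proves \eqref{item:other}.

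For \eqref{item:exact}, note that $\Wb$ is the tensor category of a bimodule $\mathcal{Y}$ over its weight zero part $\mathcal{H}$, where $\mathcal{Y}$ is semi-free on the $y_e$ and $t_v$. The weight one part of the Hochschild homology of a tensor algebra is
\[
 HH_j(\Wb)_1 = HH_j(\mathcal{H},\mathcal{Y}) \oplus B\, HH_{j-1}(\mathcal{H},\mathcal{Y}).
\]
This holds over $\Z$, because the circle acts freely on cyclic words containing exactly one letter from $\mathcal{Y}$. Since $\mathcal{Y}$ is semi-free, $HH_*(\mathcal{H},\mathcal{Y})$ is computed by the closed words consisting of one $y_e$ or $t_v$ followed by an element of $\mathcal{H}$. The contractible ones have degree $1$ or $2$. So for $j = 3$, every contractible class lies in the second summand.
\end{proof}

There are now two cases, depending on whether or not $L$ is detected by the fibre at some infinite vertex.

\begin{prop} \label{th:spheres}
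If $E_v \simeq 0$ for all infinite $v$, then $L$ is a connected sum of $m \geq 0$ copies of $S^1 \times S^2$.
\end{prop}

\begin{proof}
In this case $f$ itself factors through $\Wb$. Let $\sum_v \lambda_v\, \delta t_v$, with $\lambda_v \in \Z$, be the image of $\sigma_1$ in \eqref{eq:relative}. If $Q_v$ is a sphere, then $\lambda_v \neq 0$. To see this, apply (F3) to the core $Q_v$ in place of $L$. Its complex Floer module is one-dimensional, and has no $\Ext^3$ over $\Wb_-$. So its top class is dual to $\delta t_v$, and that class pairs nontrivially with $\sigma$.

Let $\xi$ be an irreducible complex representation of a finite quotient of $\pi$, and $X = E \otimes_A \xi$. It vanishes at the infinite vertices, so its self-extensions over $\W$ and $\Wb$ agree. By Lemma \ref{th:faithful}, $\Ext^3(X,X) = H^3(L;\End\,\xi)$ is one-dimensional. Choose $v$ with $H^*(X_v) \neq 0$, and a rank one projection of degree zero on that space. Through \eqref{eq:relative}, it defines a class in $\Ext^3(X,X)$ whose pairing with $\sigma$ is $\pm\lambda_v$. This class is therefore a generator, and it restricts to zero on $\Wb_-$. By Lemma \ref{th:weight}\eqref{item:other}, all of $H^3(L;\End\,\xi)$ pairs trivially with $f_*\sigma_w$, for $w \neq 1$.

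Let $u_w$ be the image of $f_*\sigma_w$ in $HH_3(A,\Z\pi)$, which by Poincar\'e duality is the centre of $\Z\pi$. We have just shown that for $w \neq 1$, the element $u_w$ has zero trace in every $\xi$. By residual finiteness, $u_w = 0$. Since $\sum_w u_w = 1$, we get $u_1 = 1$. The coefficient of the identity in $u_1$ is obtained by taking the component of $f_*\sigma_1$ which lies on contractible loops in $L$, and evaluating at the base point of the loop. So that component has the same image in $H_3(\pi;\Z)$ as $[L]$. But $f_*\sigma_1 = Bf_*\tau$, hence this image is zero. It follows that $L$ has no spherical or aspherical prime summand.
\end{proof}

Assume from now on that $E_v \not\simeq 0$ for some infinite $v$, and let $k = \mathbb{F}_p$ again. By Lemma \ref{th:concentration}, the functors $f_\Gamma: \W \rightarrow \Perf(\Z\Gamma)$ factor through $\Wb$, compatibly for all finite quotients $\Gamma$ of $\pi$. Consider
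\[
 \mathbf{H} = \varinjlim_\Gamma H^3(\Gamma;k^\Gamma) = \varinjlim_\Gamma H^3(\pi;k^\Gamma),
\]
where $k^\Gamma$ is the bimodule dual to $k\Gamma$, and the equality comes from goodness. This space carries two linear forms: the pairing $I$ with $[L]$, and the pairing $J$ with the classes $B(f_\Gamma)_*\tau$. If $a \in H^3(\Gamma;k)$, and $\phi$ is the characteristic function of the identity in $\Gamma$, then
\begin{equation} \label{eq:cyclic}
 I(a\phi) = \langle a,[L] \rangle, \qquad J(a\phi) = 0,
\end{equation}
because $B$ vanishes on the summand belonging to the identity.

\begin{prop} \label{th:trace}
If $c \in H^3(\Gamma;k^\Gamma)$ satisfies $\Theta_v(c) = 0$ for all infinite $v$, then $I(c) = J(c)$.
\end{prop}

\begin{proof}
Put $N = k^\Gamma$, and let $c' \in HH^3(\Wb,N_E)$ be the pullback of $c$. Its restriction to $\F$ is zero by Lemma \ref{th:image}. Its restriction to $\Z G_v$, for infinite $v$, is zero by assumption. The category $\Wb_-$ is the free product of $\F$ and these group rings. In the corresponding Mayer--Vietoris sequence, the term preceding $HH^3(\Wb_-,N_E)$ is the sum of the $H^2(N_E(v,v))$ over infinite $v$, which vanishes by Lemma \ref{th:concentration}. So $c'$ restricts to zero on $\Wb_-$.

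The pairing of $c'$ with Hochschild homology is defined through the bimodule map $N_E \rightarrow \Hom(\Wb,k)$ dual to $f_\Gamma$. Lemma \ref{th:weight} now gives
\[
 I(c) = \textstyle\sum_w \langle c',\sigma_w \rangle = \langle c',\sigma_1 \rangle = \langle c',B\tau \rangle = J(c). \qedhere
\]
\end{proof}

{\em References.} For the Hochschild and cyclic homology of tensor algebras see \cite{loday}. Lemma \ref{th:weight}\eqref{item:exact} is a form of the familiar exactness of the Calabi--Yau structure on a Ginzburg algebra. The observation that such exactness is incompatible with a nonzero fundamental class in group homology is due to Davison \cite{davison} and, in the language of dilations, to Seidel--Solomon \cite{ss}. Integer coefficients were used to exclude finite fundamental groups in \cite{gp}.

\section{Proof of Theorem \ref{th:main}}

We begin with part \eqref{item:sum}. In view of Proposition \ref{th:spheres}, we may keep the assumption that $E_v \not\simeq 0$ for some infinite $v$.

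\begin{lemma} \label{th:inject}
For every $P$, the map $i: \pi_P \rightarrow G$ is injective.
\end{lemma}

\begin{proof}
Suppose that it is not. If $P$ is spherical, the map is trivial, since $G$ is torsion-free; in that case we choose $p$ to divide $|\pi_P|$. If $P$ is aspherical, any $p$ will do. We claim that each $\Theta_v$ vanishes on the summand $H^3(\pi_P;N)$ of \eqref{eq:summands}, for every finite bimodule $N$.

First, there is an inclusion $N \rightarrow N' = k^{\Gamma} \otimes N$ such that
\begin{equation} \label{eq:dies}
 H^3(\pi_P;V \otimes N) \longrightarrow H^3(\pi_P;V \otimes N')
\end{equation}
is zero for all finite $G$-modules $V$ simultaneously. In the spherical case, take $\Gamma = \pi_P$, which is a retract of $\pi$; then the target vanishes. In the aspherical case, take a nontrivial $h \in \ker(i) \cap \pi_P$ acting trivially on $N$. It has infinite order and acts trivially on every $V$, so (T2) and Lemma \ref{th:efface} apply.

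Next, choose a finite quotient $G_0$ of $G_v$ through which the action on $N'_v$ factors, and put $V = kG_0$. Then $V \otimes N_v \rightarrow V \otimes N'_v$ is an injection of free $kG_0$-modules, so it splits, and is injective on $H^3(G_v;-)$. Together with \eqref{eq:twist} and \eqref{eq:dies}, this shows that $\Theta_v$ vanishes on $H^3(\pi_P;V \otimes N)$. Finally, the augmentation $V \rightarrow k$ maps this group onto $H^3(\pi_P;N)$. In the aspherical case that follows from right exactness, and in the spherical case from the fact that $\pi_P$ acts trivially on $V$. This proves the claim.

Take $a \in H^3(\pi_P;k)$ with $\langle a,[P] \rangle \neq 0$. It is pulled back from a finite quotient $\Gamma$ of $\pi$. With $\phi$ as in \eqref{eq:cyclic}, the class $a\phi$ lies in the summand $H^3(\pi_P;k^\Gamma)$, so it is annihilated by all $\Theta_v$. Proposition \ref{th:trace} now contradicts \eqref{eq:cyclic}.
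\end{proof}

In particular, every $P$ is aspherical. Its fundamental group is freely indecomposable and not cyclic. By the Kurosh subgroup theorem and (T4), $i$ identifies it, up to conjugacy, with a finite index subgroup of $\pi_1(Q')$, for a unique aspherical prime summand $Q'$ of one of the cores. Our remaining task is to show that the index is one, and that no $Q'$ is used twice.

\begin{lemma} \label{th:detect}
If $c \in H^3(\pi;k)$ satisfies $\Theta_v(c) = 0$ for all infinite $v$, then $\langle c,[L] \rangle = 0$.
\end{lemma}

\begin{proof}
Regard $c$ as an element of $\mathbf{H}$, by multiplying it with the constant function $1$. By Proposition \ref{th:trace}, it is enough to show that $J(a \cdot 1) = 0$ for each $P$ and each $a \in H^3(\pi_P;k)$.

Since $\pi_P$ has finite index in a free factor of $G$, it inherits its full profinite topology from $G$. So there is a finite quotient $G_0$ of $G$ such that $a$ is pulled back from the image $P_0$ of $\pi_P$ in $G_0$. Consider the homomorphisms $\pi \rightarrow G_0$ induced by $i$, and $\pi \rightarrow \pi_P \rightarrow P_0$ induced by the retraction. Let $\phi_0$ and $\phi_1$ be the characteristic functions of their kernels. They are locally constant class functions on $\widehat{\pi}$, and they agree on $\widehat{\pi}_P$.

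For $\Gamma$ sufficiently large, $f_\Gamma$ respects the gradings by $G_0$. Since $\tau$ is contractible, $(f_\Gamma)_*\tau$ is supported on conjugacy classes with trivial image in $G_0$. Hence $J(a \cdot 1) = J(a\phi_0)$. On the other hand, $J(a\phi_1) = 0$ by \eqref{eq:cyclic}. It therefore suffices to show that $a(\phi_0 - \phi_1) = 0$ in $\mathbf{H}$.

This class lies in $H^3(\pi_P;k^\Gamma)$, which is the space of coinvariants for conjugation by $\pi_P$. So it vanishes if the sum of $\phi_0 - \phi_1$ over each $\pi_P$-orbit in $\Gamma$ is zero. That is the case as soon as all orbits in its support have size divisible by $p$. The support of $\phi_0 - \phi_1$ in $\widehat{\pi}$ is compact and disjoint from $\widehat{\pi}_P$. By (T3), $\widehat{\pi}_P$ acts freely on it, and by (T2) that group has a finite quotient of order divisible by $p$. Hence each point of the support has an orbit of size divisible by $p$ in some finite quotient of $\pi$. The same is then true for nearby points and for all larger quotients, and compactness completes the proof.
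\end{proof}

Let $S$ be the set of vertices $v$ such that $Q_v$ has an aspherical prime summand and $U_v \neq 0$. It does not depend on $p$. For $v \in S$ we have $\End(U_v) = k$, by Lemma \ref{th:rank}. For an infinite vertex outside $S$, either $U_v = 0$ or $G_v$ is free. So at such a vertex, $\Theta_v$ vanishes on $H^j(\pi;V)$ for $j \geq 2$ and all finite $G$-modules $V$.

\begin{lemma} \label{th:iso}
The map $i^*: \bigoplus_{v \in S} H^3(G_v;k) \rightarrow H^3(\pi;k)$ is an isomorphism.
\end{lemma}

\begin{proof}
Injectivity follows from \eqref{eq:projection}. For surjectivity, we first consider a class $b \in H^2(\pi;V)$, where $V$ is a finite $G$-module. Set
\[
 \beta = (\Theta_v b)_{v \in S} \in \bigoplus_{v \in S} H^2(G_v;V) \subset H^2(G;V).
\]
By \eqref{eq:projection}, $b - i^*\beta$ is annihilated by all $\Theta_v$. Then so is its product with any class in $H^1(\pi;V^*) = H^1(L;V^*)$. By Lemma \ref{th:detect} and Poincar\'e duality, $b - i^*\beta$ has zero image in $H^2(L;V)$. Since $H^2(\pi;V) \rightarrow H^2(L;V)$ is injective, $b = i^*\beta$.

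By Lemmas \ref{th:inject} and \ref{th:efface}, together with (T2), there is a finite quotient $G_0$ of $G$ such that $H^3(\pi;k) \rightarrow H^3(\pi;k^{G_0})$ vanishes; here $G$ acts on $k^{G_0}$ by translation. With $V = k^{G_0}/k$, the connecting map $H^2(\pi;V) \rightarrow H^3(\pi;k)$ is therefore onto. Since it commutes with $i^*$, the result follows.
\end{proof}

The source in Lemma \ref{th:iso} has a basis indexed by the aspherical prime summands $Q'$ of the cores $Q_v$, $v \in S$. The target has a basis indexed by the summands $P$. The matrix of $i^*$ is the reduction of an integer matrix, which for each $P$ has at most one nonzero entry, namely the index of $\pi_P$ in the corresponding $\pi_1(Q')$, with a sign. This matrix is invertible modulo every prime, so it is a signed permutation matrix. By (T4), the summands $P$ and $Q'$ correspond bijectively, and corresponding summands are diffeomorphic by a map whose degree is the matrix entry.

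For fixed $v \in S$ all these signs are the same. Indeed, $M$ is homotopy equivalent to a wedge of the cores and circles, and projection to one core gives a map $L \rightarrow Q_v$ inducing $\rho_v i$. If its degree is $d_v$, the image of $[L]$ in $H_3(G_v;\Z)$ is $d_v$ times the sum of the $[Q']$. So $L$ and $\#_{v \in S} (d_v Q_v)$ have the same oriented aspherical summands, and neither has any spherical ones. Finally, \eqref{eq:projection} shows that $\bigoplus_{v \in S} H^1(Q_v;k)$ injects into $H^1(L;k)$. Hence $L$ has at least as many summands $S^1 \times S^2$ as these cores have together. This completes the proof of part \eqref{item:sum}.

Now allow arbitrary cores. The group $G$ is a free product of finite groups, groups of aspherical manifolds, and a free group. Let $\tilde{G}$ be the kernel of its projection to the direct product of the finite factors. It is torsion-free and has finite index. The associated cover $\tilde{M}$ is again a plumbing of the kind we are considering, so part \eqref{item:sum} applies to a component $\tilde{L}$ of the preimage of $L$. The kernels of $\pi_1(L) \rightarrow G$ and $\pi_1(\tilde{L}) \rightarrow \tilde{G}$ are the same. By Proposition \ref{th:spheres} and Lemma \ref{th:inject}, this normal subgroup meets the groups of all irreducible summands of $\tilde{L}$ trivially. So it is free by the Kurosh theorem, which is part \eqref{item:kernel}.

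A free group is torsion-free, so the group of a spherical summand of $L$ injects into $G$, and is then conjugate into some $G_v$. If $P$ is an aspherical summand, a finite cover of it is a summand of $\tilde{L}$. Thus $i$ is injective on a finite index subgroup of the torsion-free group $\pi_P$, hence on all of it. Its image is conjugate into an aspherical factor of $G$, and therefore lies in $\tilde{G}$. This means that $P$ itself is a summand of $\tilde{L}$, and by part \eqref{item:sum} it is diffeomorphic to an aspherical summand of a core of $\tilde{M}$. Those are copies of aspherical summands of the $Q_v$, which proves part \eqref{item:summands}. \qed

\end{document}
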